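# Scalar curvature of complex surfaces of finite volume and a local Seiberg–Witten inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a complex hyperbolic surface with cusps. We show that a complete Einstein metric of finite volume on $X$ is the symmetric one as soon as its universal cover is not collapsed. No asymptotic model is prescribed in the cusps. We also prove Le Brun's sharp bound for the $L^2$ norm of the scalar curvature on quasi-projective surfaces with residually finite fundamental group, for all metrics of finite volume whose universal cover has bounded geometry. Following Rollin, we obtain solutions of the Seiberg–Witten equations as limits of solutions on compactifications. Since no model is available to locate the Chern class of the limit, we control it by a dimension count, whose error is bounded by the area of the hypersurface along which the manifold is cut.

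## 1. Introduction

Is the symmetric metric the only Einstein metric on a complex hyperbolic surface? In the compact case Le Brun [L] proved that it is, using a sharp Seiberg–Witten estimate for the scalar curvature.

In finite volume, the estimate and the uniqueness theorem have been obtained for metrics with prescribed behaviour at infinity. Biquard [Bq] treated metrics asymptotic to the complex hyperbolic cusp. Rollin [Ro] treated parabolic ends of ruled surfaces. He approximates the metric by smooth metrics on a compactification and passes to the limit in the solutions of suitably perturbed equations. This scheme was carried over to other model ends by Di Cerbo [DC] and Xu [X].

For real hyperbolic manifolds, the entropy method gives volume rigidity without any asymptotic model ([BCS], [St]). It does not give the sharp bound needed for complex hyperbolic surfaces. We remove the asymptotic model in that case.

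**Theorem A.** *Let $X=\mathbb{CH}^2/\Gamma$, where $\Gamma\subset\mathrm{PU}(2,1)$ is a torsion-free non-uniform lattice. Let $g$ be a complete Einstein metric of finite volume on $X$. Suppose that the volumes of the unit balls in the universal cover of $(X,g)$ have a positive lower bound. Then $(X,g)$ is isometric to a constant multiple of the complex hyperbolic metric.*

*Remark.* The hypothesis on the cover holds if $g$ has nonpositive sectional curvature. It also holds if $g$ is merely bi-Lipschitz to the symmetric metric.

Call a complete metric **admissible** if it has finite volume and bounded sectional curvature, and if its universal cover has positive injectivity radius. This is the class studied by Cheeger and Gromov [CG1]. On an oriented four-manifold, such a metric has characteristic numbers $\chi(g)$ and $\tau(g)$, defined by

$$(2\chi\pm3\tau)(g)=\frac1{4\pi^2}\int\Big(\frac{s^2}{24}+2|W^\pm|^2-\frac{|\mathring r|^2}2\Big).\tag{1.1}$$

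We write $s_-=\max(-s,0)$.

**Theorem B.** *Let $X$ be a non-compact connected smooth quasi-projective surface with residually finite fundamental group. Every admissible metric $g$ on $X$ satisfies*

$$\int_X s_-^2\ \ge\ 32\pi^2\,(2\chi+3\tau)(g).$$

*If the right side is positive, equality holds exactly when the universal cover is Kähler–Einstein with $s<0$, for a complex structure compatible with the orientation.*

The right side does not depend on $g$ ([CG1]; see Proposition 3.2). Thus an admissible Kähler–Einstein metric with $s<0$ minimizes $\int s_-^2$ among all admissible metrics.

**Corollary.** *Let $(X,g_0)$ be a non-compact manifold of finite volume covered by $\mathbb{CH}^2$, or by $\mathbb H^2\times\mathbb H^2$ with factors of equal curvature. Let $s_0$ be its scalar curvature. Every admissible $g$ satisfies $\int s_-^2\,\mathrm{vol}^g\ge\int s_0^2\,\mathrm{vol}^{g_0}$, with equality exactly when the universal covers are homothetic. In particular, $s\ge s_0$ implies $\mathrm{vol}(g)\ge\mathrm{vol}(g_0)$.*

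This includes torsion-free Hilbert modular surfaces and products of two punctured hyperbolic curves.

The main difficulty is the following. In [Ro] the cap that closes the manifold is built from the model. Its positive curvature compensates a perturbation concentrated near the divisor, and a Poincaré inequality keeps the limiting connection in the correct $L^2$ Chern class. For a general metric we know neither the geometry nor the topology of a cross-section of the end. An unknown part of $c_1^2$ can then be lost in the cap.

We therefore use an arbitrary cap, placed behind a long cylinder. We show that a loss in $c_1^2$ would give the limiting solution negative virtual dimension, which is impossible for a generic perturbation. The outcome is a local inequality.

Fix a sequence $\Lambda=(\Lambda_k)$ of positive numbers. A **block** is a compact connected oriented Riemannian four-manifold $\Omega$ with non-empty boundary $Y$, such that the metric is a product near $Y$ and

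$$\mathrm{inj}(Y)\ge\Lambda_0^{-1},\qquad|\nabla^k\mathrm{Rm}_Y|\le\Lambda_k\quad(k\ge0).$$

Nothing is assumed about the interior. We write $|Y|$ for the volume of $Y$.

**Theorem C.** *There is a constant $C=C(\Lambda)$ with the following property. Suppose that a block $\Omega$ embeds smoothly, preserving orientation, in a closed manifold $M$ which either is symplectic, or has $b^+\ge2$ and a non-zero Seiberg–Witten invariant. Then*

$$\int_\Omega s_-^2\ \ge\ 32\pi^2\big(2\chi(\Omega)+3\tau(\Omega)\big)-C|Y|.$$

*Remarks.*

- The embedding need not be related to the metric, and $C$ does not depend on the topology of $Y$ or $M$.
- That large energy forces negative dimension is the mechanism behind the finiteness theorems of [KM, §16]. Dimension counts on cylindrical ends were used by Frøyshov [F] to restrict intersection forms. Here the count is made quantitative by the bounds on eta invariants of Cheeger–Gromov [CG2] and Ramachandran [Ra].
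- Our treatment of degenerate limits is a Lipschitz variant of the thickened moduli spaces of [MMR].

In Section 2 we approximate an admissible metric by blocks contained in finite covers, with boundaries that are small compared with the degree. Section 3 compares their characteristic numbers with those of $X$. In §4.2 we deduce all the theorems from two propositions, which are proved in §§4.3–4.5.

*On the hypothesis at infinity.* Without an assumption on the universal cover, the integrals (1.1) are not determined by the topology, even for bounded curvature and finite volume [CG1]. We do not know whether that assumption can be dropped from Theorem A or from the Corollary.

## 2. Metrics of finite volume

### 2.1. A basic example

Up to a finite cover, a complex hyperbolic cusp is $[0,\infty)\times N$, where $N$ is a circle bundle over a flat torus with connection form $\theta$. Consider

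$$dt^2+a(t)^2(dx^2+dy^2)+b(t)^2\theta^2 .$$

The symmetric metric corresponds to $a=e^{-t}$ and $b=e^{-2t}$, up to constants. The metric is admissible on the end whenever $\int a^2b\,dt<\infty$ and the following are bounded: the ratio $b/a^2$, and the first two derivatives of $\log a$ and $\log b$. So the volume may decay polynomially, and the metric need not approach any model. A general admissible metric need not respect this fibration at all.

### 2.2. Einstein metrics

**Lemma 2.1.** *A complete Einstein four-manifold of finite volume is admissible if the unit balls of its universal cover have volume at least $v>0$.*

*Proof.* By scaling and the Bishop–Gromov inequality, we may assume $|\mathrm{Ric}|\le3$. We use two results.

- In a four-manifold with $|\mathrm{Ric}|\le3$, a unit ball of volume at least $v$ satisfies $\int|\mathrm{Rm}|^2\le C(v)$ [CN].
- There is a universal $\epsilon>0$ such that, for an Einstein four-manifold with this normalization, $\int_{B_1(x)}|\mathrm{Rm}|^2\le\epsilon$ implies a universal curvature bound on $B_{1/2}(x)$ [CT].

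Let $\tilde x$ be a lift of $x$, and let $n$ be the number of lifts of $x$ in $B_2(\tilde x)$. Each point of $B_1(x)$ has at most $n$ lifts in $B_1(\tilde x)$ and at least $n$ lifts in $B_3(\tilde x)$. Hence

$$v\le n\,\mathrm{vol}\,B_1(x),\qquad n\int_{B_1(x)}|\mathrm{Rm}|^2\le C'(v).$$

As $x\to\infty$ we have $\mathrm{vol}\,B_1(x)\to0$, so $\int_{B_1(x)}|\mathrm{Rm}|^2\to0$. The curvature is therefore bounded. The injectivity radius of the cover is then bounded below by [CGT]. ∎

### 2.3. Approximation by blocks

Call an admissible metric **regular** if all covariant derivatives of its curvature are bounded.

Let $g$ be admissible. Shi's Ricci flow [Sh] gives regular metrics $g_t$, for small $t>0$, which converge to $g$ smoothly on compact sets. They are uniformly equivalent to $g$ and have uniformly bounded curvature. By dominated convergence,

$$\int s_-^2,\quad\chi(g_t),\quad\tau(g_t)\quad\text{converge to their values for }g\text{ as }t\to0.\tag{2.1}$$

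The next statement is a form of the chopping construction of Cheeger and Gromov [CG3].

**Proposition 2.2.** *Let $g$ be a regular metric on a non-compact connected oriented four-manifold $X$ with residually finite fundamental group. There is $\Lambda$ such that, for every compact $K\subset X$ and every $\epsilon>0$, there is a finite cover $X'$ with the following property.*

*Every finite normal cover $\hat X\to X$ dominating $X'$, say of degree $d$, contains a domain $\Omega$ with the metric of a block such that:*

1. *$\Omega$ contains the preimage of $K$, and its metric equals $g$ there;*
2. *$|Y|\le\epsilon d$;*
3. *the integrals over $\Omega$ of $s_-^2$ and of the integrands in (1.1) differ by at most $\epsilon d$ from $d$ times the corresponding integrals over $X$.*

*Proof.* Enlarge $K$ so that it is connected and $\pi_1(K)\to\pi_1(X)$ is onto. Its preimage in any connected cover is then connected. Let $\rho$ be the distance from a point of $X$, and take $R$ large, with $K\subset\{\rho<R-2\}$. Let $2i_0\le 1$ be a lower bound for the injectivity radius of the universal cover.

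Only finitely many conjugacy classes of $\pi_1(X)$ contain a non-trivial loop of length at most $2i_0$ based in $\{\rho\le R+4\}$. Choose a finite normal cover $X'$ whose group avoids these classes. In $\hat X$ the injectivity radius is at least $i_0$ over that set. All constants below are independent of $R$ and $\hat X$.

A partition of unity gives a function $f_0$ on $\{|\rho-R|\le2\}\subset\hat X$ with bounded derivatives of all orders and $|f_0-(\rho-R)|\le\frac14$. Cover $\{|\rho-R|\le1\}$ by balls of radius $i_0/4$. We may split them into a bounded number of families, so that the doubled balls in each family are disjoint.

Consider a family of functions on a closed ball, bounded in every $C^k$. For each $\delta>0$ there is $c>0$ such that every member $F$ admits a constant $|a|\le\delta$ with

$$|F+a|+|dF|\ge c .$$

This follows from Sard's theorem and the precompactness of the family.

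Treat the families of balls in turn. On each ball add such a constant, multiplied by a bump function equal to $1$ on the ball and supported in its double. At each stage take $\delta$ small enough to preserve the earlier inequalities with half their constants. We obtain a function $f$ with bounded derivatives, $|f-f_0|\le\frac14$, and $|f|+|df|\ge c'>0$.

The hypersurface $f=0$ lies in $\{|\rho-R|\le\frac12\}$. The flow of $\nabla f/|\nabla f|^2$ gives it a collar of uniform width, with uniform bounds on all derivatives. So it has bounded geometry, and its volume is at most $Cd\,\mathrm{vol}\{\rho\ge R-1\}$.

Let $\Omega$ be the component of $\{\rho\le R-1\}\cup\{f\le0\}$ that contains the preimage of $K$. In the collar, interpolate between $g$ and a product metric. The curvature stays bounded. Since $X$ has finite volume, (2) and (3) hold if $K$ was first taken large enough and $R$ is large. ∎

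## 3. Characteristic numbers

From now on, $C$ denotes a constant depending only on $\Lambda$.

### 3.1. Spectral estimates on the boundary

**Lemma 3.1.** *Let $Y$ be the boundary of a block. Let $D$ be its odd signature operator, or the Dirac operator of a $\mathrm{spin}^c$ connection whose curvature has all derivatives bounded in terms of $\Lambda$. Then $|\eta(D)|\le C|Y|$, and $D$ has at most $C(\Lambda,a)|Y|$ eigenvalues in $[-a,a]$. In particular, the Betti numbers of $Y$ are at most $C|Y|$.*

*Proof.* The kernel of $e^{-D^2}$ is bounded on the diagonal by the local geometry. This gives the eigenvalue count. The bound on the eta invariant is that of [CG2] for the signature operator and of [Ra] for Dirac operators. ∎

Since $b_0(Y)\ge1$, universal additive constants can be absorbed in $C|Y|$.

### 3.2. Independence of the metric

The following is due to Cheeger and Gromov [CG1]. We include the short proof that applies here.

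**Proposition 3.2.** *Let $X$ be as in Theorem B. For admissible $g$ we have $\chi(g)=\chi(X)$, and $\tau(g)$ is independent of $g$. If $g$ is regular, the blocks of Proposition 2.2 satisfy*

$$|\chi(\Omega)-d\chi(g)|+|\tau(\Omega)-d\tau(g)|\le C\epsilon d.\tag{3.1}$$

*Proof.* The Gauss–Bonnet theorem, the signature theorem of [APS] and Lemma 3.1 give (3.1).

The manifold $X$ is the interior of a compact manifold with boundary. Take for $K$ a compact deformation retract of $X$. Then $H_i(\Omega)\to H_i(\hat X)$ is onto. By the Mayer–Vietoris sequence, its kernel lies in the image of $H_i(Y)$. Consequently

$$\tau(\Omega)=\tau(\hat X),\qquad|\chi(\Omega)-d\chi(X)|\le\sum_ib_i(Y)\le C\epsilon d .$$

Letting $\epsilon\to0$ gives $\chi(g)=\chi(X)$. For two regular metrics we may use the same cover $\hat X$, so their signature integrals agree. The general case follows from (2.1). ∎

## 4. Seiberg–Witten equations

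### 4.1. The equations on a block with a cylindrical end

Let $\Omega$ be a block with a $\mathrm{spin}^c$ structure. Put

$$Z=\Omega\cup([0,\infty)\times Y),\qquad\Omega_T=\Omega\cup([0,T]\times Y).$$

Fix a closed ball $\mathcal B$ in the interior of $\Omega$. Let $\mathcal P$ be the Fréchet space of smooth real self-dual forms supported in $\mathcal B$. For $\varpi\in\mathcal P$, the equations for $u=(A,\psi)$ are

$$D_A\psi=0,\qquad F_A^+=q(\psi)+i\varpi.\tag{4.1}$$

Here $A$ is a connection on the determinant line, and $|q(\psi)|^2=|\psi|^4/8$. With $\Delta=d^*d$, the Lichnerowicz formula gives

$$2\Delta|\psi|^2+4|\nabla_A\psi|^2+s|\psi|^2+|\psi|^4=O(|\varpi||\psi|^2).\tag{4.2}$$

On the cylinder, a solution in temporal gauge is a path $u(t)=(B(t),\Psi(t))$. It follows the downward gradient flow of the Chern–Simons–Dirac functional $\mathcal L$; see [KM, §4], where the spinor is $\psi/\sqrt2$. Write $c_1(A)=\frac i{2\pi}F_A$ and $h(t)=\int_Y\langle D_B\Psi,\Psi\rangle$. For $t_1\le t_2$,

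$$0\le\mathcal L(t_1)-\mathcal L(t_2)=-\frac{\pi^2}2\int_{[t_1,t_2]\times Y}c_1(A)^2+\frac14\big(h(t_1)-h(t_2)\big).\tag{4.3}$$

At a critical point of $\mathcal L$ we have $D_B\Psi=0$, and $F_B$ is a quadratic expression in $\Psi$. The maximum principle gives $|\Psi|^2\le\sup_Ys_-\le C$. Elliptic regularity on balls of fixed radius then bounds all derivatives of $F_B$ in terms of $\Lambda$.

By a **monopole** we mean a smooth solution of (4.1) on $Z$ which is in temporal gauge on the cylinder and converges in $C^\infty(Y)$ to a critical point as $t\to\infty$. For a monopole, the limit

$$c^2(u)=\lim_{T\to\infty}\int_{\Omega_T}c_1(A)^2$$

exists, by Stokes' theorem.

#### A key lemma

Set $r(u)=8|\nabla_A\psi|^2+(|\psi|^2-s_-)^2$.

**Lemma 4.1.** *If $\|\varpi\|_\infty\le1$, every monopole satisfies*

$$32\pi^2c^2(u)+\int_\Omega r(u)\le\int_\Omega s_-^2+C|Y|+C_\Omega\|\varpi\|_\infty,$$

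*where $C_\Omega$ depends on the block but not on $u$ or $\varpi$.*

*Proof.* Put $v=|\psi|^2$. By (4.2) and the maximum principle, $v$ is bounded on $Z$ by a constant depending only on the block.

On the cylinder, let $a=\sup_Ys_-\le C$. There $2\Delta v-av+v^2\le0$, while $U=a+12/t^2$ satisfies the opposite inequality. Since $\limsup_{t\to\infty}v\le a$, comparison gives $v\le U$. So $v\le C$ for $t\ge1$.

Integrate (4.2) against a cutoff supported in $[1,4]\times Y$. This gives $\int_{[2,3]\times Y}|\nabla_A\psi|^2\le C|Y|$. Hence some $t_1\in[2,3]$ has $|h(t_1)|\le C|Y|$.

We have $h(t)\to0$ as $t\to\infty$, so (4.3) yields

$$32\pi^2c^2(u)\le8\int_{\Omega_{t_1}}|F_A^+|^2+16h(t_1)\le\int_{\Omega_3}v^2+C|Y|+C_\Omega\|\varpi\|_\infty .$$

Now integrate (4.2) against a cutoff equal to $1$ on $\Omega_3$ and supported in $\Omega_4$. Using

$$2(sv+v^2)\ge v^2+(v-s_-)^2-s_-^2,$$

we obtain

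$$\int_{\Omega_3}\big(v^2+r(u)\big)\le\int_\Omega s_-^2+C|Y|+C_\Omega\|\varpi\|_\infty .$$

The two inequalities prove the lemma. ∎

### 4.2. Proof of the theorems

We admit for the moment the following two propositions.

**Proposition 4.2.** *Suppose that $\Omega\subset M$, that $b^+(M)\ge2$, and that the $\mathrm{spin}^c$ structure is the restriction of one with non-zero Seiberg–Witten invariant. Then a monopole exists for every $\varpi\in\mathcal P$.*

**Proposition 4.3.** *Suppose that $b^+(\Omega)\ge1$. For $\varpi$ outside a meagre subset of $\mathcal P$, every monopole satisfies*

$$c^2(u)\ge2\chi(\Omega)+3\tau(\Omega)-C|Y|.$$

*Proof of Theorem C.* The radical of the intersection form of $\Omega$ has dimension at most $b_2(Y)$. Hence

$$2\chi(\Omega)+3\tau(\Omega)\le2+5b^+(\Omega)+2b_2(Y).\tag{4.4}$$

If $b^+(\Omega)\le1$, the right side is at most $C|Y|$ and there is nothing to prove.

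Otherwise $b^+(M)\ge2$. In the symplectic case, the canonical $\mathrm{spin}^c$ structure has non-zero invariant [T]. By Baire's theorem we may choose a generic $\varpi$ so small that $C_\Omega\|\varpi\|_\infty\le|Y|$. The two propositions and Lemma 4.1 give a monopole with

$$32\pi^2\big(2\chi(\Omega)+3\tau(\Omega)\big)+\int_\Omega r(u)\le\int_\Omega s_-^2+C|Y|.\tag{4.5}$$

Since $r(u)\ge0$, the theorem follows. ∎

*Proof of Theorem B.* A finite cover of $X$ is quasi-projective, so it is an open subset of a smooth projective surface. Theorem C therefore applies to the blocks of Proposition 2.2. If $g$ is regular, divide the inequality by $d$, use (3.1), and let $\epsilon\to0$. For general $g$, use (2.1).

Suppose now that equality holds with positive right side. Take regular metrics $g_j=g_{t_j}$ with $t_j\to0$, and compact sets $K_j$ exhausting $X$. Apply Proposition 2.2 to $g_j$ and $K_j$, with $\epsilon_j$ so small that all errors divided by the degree $d_j$ tend to zero. By (4.4), $b^+(\Omega_j)\ge2$ for large $j$. By (4.5), there are monopoles $u_j$ with

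$$d_j^{-1}\int_{\Omega_j}r(u_j)\longrightarrow0 .$$

Let $p_j:\tilde X\to\hat X_j$ be the universal covering, and let $G_j$ be the deck group of $\hat X_j\to X$. A compact set $\tilde K\subset\tilde X$ contains at most $m(\tilde K)$ points over any point of $X$. So, for large $j$,

$$\frac1{d_j}\sum_{\gamma\in G_j}\int_{\tilde K}(\gamma p_j)^*r(u_j)\le\frac{m(\tilde K)}{d_j}\int_{\Omega_j}r(u_j).$$

By a diagonal argument, we can choose $\gamma_j\in G_j$ so that $(\gamma_jp_j)^*r(u_j)\to0$ in $L^1_{\rm loc}(\tilde X)$.

Let $\omega_j$ be the pullback of $-iq(\psi_j)$ by $\gamma_jp_j$. Then $|\omega_j|\to s_-/\sqrt8$ in $L^2_{\rm loc}$. Moreover $\nabla\omega_j\to0$ in $L^1_{\rm loc}$, since $|\nabla q(\psi)|\le c|\psi||\nabla_A\psi|$. A subsequence converges in $L^1_{\rm loc}$ to a parallel self-dual form $\omega$ with $|\omega|=s_-/\sqrt8$.

Thus $s_-$ is constant, and it is non-zero because $\int s_-^2>0$. So $\tilde X$ is Kähler with constant negative scalar curvature. For a Kähler metric $|W^+|^2=s^2/24$, and (1.1) becomes

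$$32\pi^2(2\chi+3\tau)(g)=\int\big(s^2-4|\mathring r|^2\big).$$

Equality therefore forces $\mathring r=0$. The same formula proves the converse. ∎

*Proof of the Corollary.* After passing to a finite cover, the lattice acts holomorphically and is a product if it is reducible. Then $X$ is quasi-projective ([BB], [Mo]), and its fundamental group is residually finite by Malcev's theorem. The metric $g_0$ is admissible and Kähler–Einstein. Theorem B and Proposition 3.2 give the inequality. They also show that, in the case of equality, the universal cover of $g$ is Kähler–Einstein.

For $\mathbb{CH}^2$ we have $\chi(g)=3\tau(g)$, so (1.1) gives $W^-=0$. A Kähler–Einstein surface with $W^-=0$ has constant holomorphic sectional curvature.

For $\mathbb H^2\times\mathbb H^2$ we have $\tau(g)=0$. Conjugating the complex structure of one factor gives a quasi-projective structure with the opposite orientation, and equality holds for it too. As in [Ro], the universal cover then has two commuting parallel complex structures, whose product splits it into two surfaces. The Einstein condition gives these surfaces the same constant negative curvature. ∎

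*Proof of Theorem A.* The metric $g$ is admissible by Lemma 2.1. By Proposition 3.2, $\chi(g)=3\tau(g)=\chi(X)>0$. Formula (1.1) and Theorem B give

$$\frac1{96\pi^2}\int s^2\le(2\chi-3\tau)(g)=\frac13(2\chi+3\tau)(g)\le\frac1{96\pi^2}\int s_-^2 .$$

Equality holds throughout. By the Corollary, $g$ is complex hyperbolic up to scale, and Mostow–Prasad rigidity [P] completes the proof. ∎

### 4.3. Convergence of solutions on the compactifications

*Proof of Proposition 4.2.* Give $\Omega'=\overline{M\setminus\Omega}$ any metric that is a product near $Y$ and agrees with the given metric on $Y$. Insert a neck $[0,\ell]\times Y$ between $\Omega$ and $\Omega'$. Since the invariant is non-zero, (4.1) has a solution $u_\ell$ on the resulting closed manifold, for every $\ell$.

By (4.2), $|\psi_\ell|$ and $|F^+_{A_\ell}|$ are bounded independently of $\ell$. So is the $L^2$ norm of $\nabla\psi_\ell$ on $\Omega$ and on each unit slab of the neck. Each unit slab therefore contains a slice on which $h$ is bounded.

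Cut $M$ along two such slices, one in the first slab and one in the last. The integral of $c_1(A_\ell)^2$ over each of the three parts is bounded above. For the outer parts this follows from the bound on $F^+$, and for the neck it follows from (4.3). The sum of the three integrals is a fixed characteristic number, so each is bounded.

It follows from (4.3) that the drop of $\mathcal L$ between the two slices is bounded. It follows in turn that $F_{A_\ell}$ is bounded in $L^2$ on every compact subset of $Z$. By the compactness theorem [KM, §5], a subsequence converges on compact sets, after gauge transformations, to a solution on $Z$. Along its cylinder $\mathcal L$ is bounded.

We now use the following convergence theorem: a solution on a half-cylinder, in temporal gauge, along which $\mathcal L$ is bounded, converges to a critical point. No non-degeneracy is required. This is a consequence of Simon's Łojasiewicz inequality [Si]; see [N, §4.2], and [MMR] for the Yang–Mills analogue. The path has finite length, and interior elliptic estimates for $\dot u$ make the convergence smooth. The limit solution is thus a monopole. ∎

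### 4.4. The linearised problem and its index

Fix a monopole $u_0=(A_0,\psi_0)$ with limit $y=(B_\infty,\Psi_\infty)$. Constants denoted by $c$ may depend on $u_0$.

#### The Hessian

Let $\mathcal H=L^2(Y;iT^*Y\oplus W^+|_Y)$, and let $\mathsf H(x)$ be the Hessian of $\mathcal L$ at a configuration $x$. The gradient of $\mathcal L$ is a polynomial of degree two. Hence $\mathsf H(x)-\mathsf H(x')$ is a bundle endomorphism depending linearly on $x-x'$.

Write $\mathsf H=\mathsf H(y)$, and let $\delta$ be the infinitesimal gauge action at $y$. Then $\mathsf H\delta=0$. The extended Hessian

$$\hat{\mathsf H}=\begin{pmatrix}\mathsf H&\delta\\ \delta^*&0\end{pmatrix}$$

is elliptic and self-adjoint [KM, §12.3]. It differs from $\hat{\mathsf H}_0=(\text{odd signature operator})\oplus D_{B_\infty}$ by a symmetric endomorphism of norm at most $C$.

The operator $\mathsf H$ vanishes on $\operatorname{im}\delta$ and has discrete spectrum on $\ker\delta^*$. Choose $\gamma>0$ so that it has no spectrum in $(-2\gamma,0)$. Let $P^-$ be the projection on its negative eigenspaces, and put $P^+=1-P^-$. These eigenspaces consist of eigenvectors of $\hat{\mathsf H}$, so $P^-$ is bounded on $L^2_{1/2}$. Denote its range there by $E$.

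Fix $T$ such that $\|\mathsf H(u_0(t))-\mathsf H\|\le\gamma/2$ for $t\ge T$. Put

$$\|w\|_\gamma^2=\int_T^\infty e^{-2\gamma(t-T)}\|w(t)\|^2_{\mathcal H}\,dt .$$

**Lemma 4.4.** *There is a bounded operator $\mathsf G:P^+\mathcal H\to E$ with the following property. Put $\mathsf R=P^--\mathsf GP^+$. If $\dot w+\mathsf H(u_0(t))w=f$ on $[T,\infty)$ and $\|w\|_\gamma,\|f\|_\gamma<\infty$, then*

$$\|w\|_\gamma\le c\big(\|w(T)\|_{\mathcal H}+\|f\|_\gamma\big),\qquad\|\mathsf Rw(T)\|_{L^2_{1/2}}\le c\|f\|_\gamma .$$

*Proof.* Consider first $\dot w+\mathsf Hw=f$, with $P^+w(T)=x$ prescribed. Its unique solution of finite norm is given by

$$P^+w(t)=e^{-(t-T)\mathsf H}x+\int_T^te^{-(t-t')\mathsf H}P^+f\,dt',\qquad P^-w(t)=-\int_t^\infty e^{(t'-t)\mathsf H}P^-f\,dt'.$$

Thus $\|w\|_\gamma\le c\|x\|+\gamma^{-1}\|f\|_\gamma$. The Cauchy–Schwarz inequality, applied to each negative eigenvector, gives $\|P^-w(T)\|_{L^2_{1/2}}\le c\|f\|_\gamma$.

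The perturbation $\mathsf H(u_0(t))-\mathsf H$ has norm at most $\gamma/2$. By a Neumann series, the perturbed equation also has a unique solution for each pair $(x,f)$, with

$$\|w\|_\gamma+\|P^-w(T)\|_{L^2_{1/2}}\le c(\|x\|+\|f\|_\gamma).$$

Define $\mathsf Gx=P^-w(T)$, where $w$ is the solution with $f=0$. The lemma follows by linearity. ∎

The operator $\mathsf R:L^2_{1/2}\to E$ has three properties that we shall use.

- It is onto, being the identity on $E$.
- It differs from $P^-$ by a compact operator.
- It annihilates the infinitesimal gauge action at $u_0(T)$. Indeed, a gauge transformation independent of $t$ produces a bounded solution of the linearised flow.

#### The operator on the compact part

Let $L$ be the linearisation at $u_0$ of the map $(A,\psi)\mapsto(F_A^+-q(\psi),D_A\psi)$. Define

$$\mathcal T=\{w=(a,\phi)\in L^2_1(\Omega_T):\ d^*a=0,\ a(\partial_t)|_{t=T}=0\},$$

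$$\mathcal F:\mathcal T\to L^2(\Omega_T)\oplus E,\qquad\mathcal Fw=(Lw,\mathsf Rw(T)).$$

Here $w(T)$ denotes the tangential boundary value.

**Lemma 4.5.** *The operator $\mathcal F$ is Fredholm, and*

$$\operatorname{ind}\mathcal F\le\tfrac14\big(c^2(u_0)-2\chi(\Omega)-3\tau(\Omega)\big)+C|Y|.$$

*Proof.* The map $w\mapsto(d^*a,a(\partial_t)|_{t=T})$ has closed range of codimension one. So it suffices to study

$$w\longmapsto\big(Lw,\ d^*a,\ a(\partial_t)|_{t=T},\ \mathsf Rw(T)\big)$$

on all of $L^2_1$. Its index is $\operatorname{ind}\mathcal F-1$.

Up to compact operators, we may replace $\mathsf R$ by $P^-$. We may also replace $(L,d^*)$ by an operator $\mathcal D$ with the same symbol, equal to $\partial_t+\hat{\mathsf H}$ near the boundary.

Let $\Pi$ be the negative spectral projection of $\hat{\mathsf H}$. The boundary problem $(\mathcal D,\Pi)$ is Fredholm, and $1-\Pi$ is compact on the boundary values of $\ker\mathcal D$ ([APS], [KM, §17]). Consequently, if a boundary operator $R'$ is Fredholm on $\operatorname{im}\Pi$, then $(\mathcal D,R')$ is Fredholm and

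$$\operatorname{ind}(\mathcal D,R')=\operatorname{ind}(\mathcal D,\Pi)+\operatorname{ind}(R'|_{\operatorname{im}\Pi}).$$

In our case $R'(x,f)=(P^-x,f)$. The range of $\Pi$ is spanned by $E$ and the vectors $(\mu^{-1}\delta f,-f)$, where $\delta^*\delta f=\mu^2f$ and $\mu>0$. On this range, $R'$ is injective with cokernel $\ker\delta$. Hence

$$\operatorname{ind}\mathcal F\le1+\operatorname{ind}(\mathcal D,\Pi).$$

Now deform $\hat{\mathsf H}$ linearly to $\hat{\mathsf H}_0$. The index changes by the spectral flow. This is bounded by the number of eigenvalues of $\hat{\mathsf H}_0$ in $[-C,C]$, hence by $C|Y|$ (Lemma 3.1).

We are left with the Atiyah–Patodi–Singer problem for $(d^*+d^+)\oplus D_{A'}$, where $A'$ equals $B_\infty$ near the boundary. By Stokes' theorem, $\int_{\Omega_T}c_1(A')^2=c^2(u_0)$. By [APS], the real index of this problem is

$$\tfrac14\big(c^2(u_0)-2\chi(\Omega)-3\tau(\Omega)\big),$$

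plus a universal linear combination of the eta invariants and kernel dimensions of the two boundary operators. Lemma 3.1 bounds these terms by $C|Y|$. ∎

**Lemma 4.6.** *If $\psi_0\not\equiv0$, the forms $((i\varpi,0),0)$ with $\varpi\in\mathcal P$ span the cokernel of $\mathcal F$.*

*Proof.* Suppose that a functional $(\xi,\sigma)$ annihilates these forms and the image of $\mathcal F$. Write $\xi=(\xi_1,\xi_2)$, where $\xi_1$ is a self-dual form and $\xi_2$ is a negative spinor.

By solving a Neumann problem, any $w\in L^2_1$ can be written as an element of $\mathcal T$ plus an infinitesimal gauge transformation. Both $L$ and $\mathsf R$ annihilate the latter. Therefore

$$\langle Lw,\xi\rangle+\sigma(\mathsf Rw(T))=0\qquad\text{for all }w\in L^2_1.$$

In particular $L^*\xi=0$ in the interior, and $\xi$ is smooth there.

On $\mathcal B$ we have $\xi_1=0$. The one-form component of $L^*\xi=0$ then says that $\xi_2$ is orthogonal to $a\cdot\psi_0$ for every imaginary covector $a$. Thus $\xi_2=0$ at the points of $\mathcal B$ where $\psi_0\ne0$. These points are dense, by unique continuation for $D_{A_0}$.

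Unique continuation for the Dirac-type operator $(L,d^*)^*$ now gives $\xi=0$ on $\Omega_T$. Since $\mathsf R$ is onto, $\sigma=0$. ∎

### 4.5. Generic perturbations

*Proof of Proposition 4.3.*

*Reducible monopoles.* Since $b^+(\Omega)\ge1$, the manifold $Z$ carries a non-zero closed self-dual form $\omega$ that decays exponentially [APS]. By Stokes' theorem, $\int_ZF_A\wedge\omega$ has the same value for all monopoles. If $\psi\equiv0$, this value is $i\int\varpi\wedge\omega$.

By unique continuation, $\omega$ does not vanish identically on $\mathcal B$. So the perturbations that admit a reducible monopole lie in a closed affine hyperplane of $\mathcal P$, which is nowhere dense.

*Irreducible monopoles.* Consider the set of all monopoles, for all $\varpi\in\mathcal P$. Give it the topology of uniform convergence on $Z$ and smooth convergence on compact sets. It is metrizable, and it is separable because monopoles have limits at infinity.

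Let $u_0$ be an irreducible monopole with $\operatorname{ind}\mathcal F<0$. We claim that $u_0$ has a neighbourhood whose perturbations form a nowhere dense subset of $\mathcal P$. Countably many such neighbourhoods cover all these monopoles. So the claim and Lemma 4.5 will prove the proposition.

Put $n=\dim\ker\mathcal F$ and $m=\dim\operatorname{coker}\mathcal F$, so that $n<m$. By Lemma 4.6, there is an $m$-dimensional subspace $V\subset\mathcal P$ mapping isomorphically onto the cokernel. Let $k:\mathcal T\to\ker\mathcal F$ be a bounded projection. For $w\in\mathcal T$ and $\nu\in V$,

$$\|w\|_{L^2_1}+|\nu|\le c\big(\|Lw-(i\nu,0)\|_{L^2}+\|\mathsf Rw(T)\|_{L^2_{1/2}}+|k(w)|\big).\tag{4.6}$$

Let $u$ be a monopole near $u_0$. Solving a Neumann problem gives a gauge transformation on $\Omega_T$, close to the identity in $C^1$, after which $u-u_0\in\mathcal T$. On $[T,\infty)\times Y$, apply the boundary value of this transformation, independently of $t$. The temporal gauge is preserved there, and the tangential boundary values match at $t=T$. If the neighbourhood is small enough, the resulting configuration is uniformly within any prescribed $\varepsilon$ of $u_0$ on both parts.

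Take two such configurations $u_1,u_2$, with perturbations $\varpi_1,\varpi_2$, and put $w=u_1-u_2$. The equations are quadratic, so on $\Omega_T$ we have

$$Lw=\big(i(\varpi_1-\varpi_2),0\big)+O(\varepsilon|w|).$$

On the half-cylinder, $w$ is bounded and

$$\dot w+\mathsf H(u_0(t))w=O(\varepsilon|w|).$$

For small $\varepsilon$, Lemma 4.4 gives

$$\|\mathsf Rw(T)\|_{L^2_{1/2}}\le c\varepsilon\|w(T)\|_{\mathcal H}\le c\varepsilon\|w\|_{L^2_1(\Omega_T)} .$$

Write $\varpi_j=\nu_j+\varpi_j'$, with $\nu_j\in V$ and $\varpi'_j$ orthogonal to $V$ in $L^2$. Apply (4.6) with $\nu=\nu_1-\nu_2$. The constants do not depend on $\varepsilon$, so the error terms can be absorbed. We obtain

$$|\nu_1-\nu_2|\le c\big(\|\varpi_1'-\varpi_2'\|_{L^2}+|k(u_1-u_0)-k(u_2-u_0)|\big).$$

Thus, on our neighbourhood, $\nu$ is a Lipschitz function of $\varpi'$ and of $k(u-u_0)\in\mathbb R^n$. Extend it to a Lipschitz map $\Phi:V^\perp\times\mathbb R^n\to V$. After shrinking the neighbourhood, $|k(u-u_0)|\le1$. All its perturbations then belong to

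$$\{\varpi'+\Phi(\varpi',z):\ \varpi'\in V^\perp\cap\mathcal P,\ |z|\le1\}.$$

This set is closed in $\mathcal P$, since the unit ball of $\mathbb R^n$ is compact. It meets each translate of $V$ in a Lipschitz image of that ball, which has measure zero because $n<m$. It therefore has empty interior. This proves the claim, and with it the proposition. ∎
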